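\documentclass[12pt,a4paper]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Sect}{\mathrm{Sect}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\met}{\langle\,,\rangle}

\begin{document}

\title{\textbf{The Dirichlet problem at infinity and the Omori-Yau principle under volume growth conditions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\footnote{\textbf{Mathematics subject classification 2020}: primary 53C21, 58J32; secondary 53C42, 31C12.\par
\textbf{Keywords}: Cartan-Hadamard manifold, Dirichlet problem at infinity, convexity, maximum principles, volume growth.}
Let $M$ be a Cartan-Hadamard manifold and let $V(r)$ be the volume of its balls. We prove that, if $\Sect\le -1$ and $e^{-r}\log\log V(r)$ is integrable at infinity, then $M$ is convex at infinity and its Dirichlet problem at infinity is solvable. In particular, the bound $\Ric\ge-\exp(Ce^{\lambda r})$ is enough for every $\lambda<1$, whereas earlier results allowed only exponential growth of the curvature. An example shows that the conclusion fails for $\lambda=1$. By the same method, Grigor'yan's volume test for stochastic completeness implies the full Omori-Yau principle for the Hessian on every Cartan-Hadamard manifold. This gives a non-immersion theorem into Euclidean cones with no lower curvature bound.
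\end{abstract}

\section{Introduction}

In \cite{O}, Omori showed that on a complete manifold $(M,\met)$ with sectional curvature bounded from below the following statement holds. It is now called the \emph{Omori-Yau maximum principle for the Hessian}.
\begin{quote}
For every $u\in C^2(M)$ with $u^*=\sup_M u<+\infty$ there are points $x_k\in M$ such that
$$
u(x_k)>u^*-\frac1k,\qquad |\nabla u|(x_k)<\frac1k,\qquad \Hess_{x_k}u<\frac1k\met .
$$
\end{quote}
Its \emph{weak} form is obtained by omitting the condition on the gradient. The curvature may in fact diverge slightly faster than quadratically, see \cite{PRS}. Mari and Rigoli \cite{MR} used the weak form to prove that an $m$-manifold of non-positive curvature cannot be isometrically immersed into a non-degenerate cone of $\mathbb R^{2m-1}$. They also raised the problem of finding general sufficient conditions for the principle other than a lower curvature bound. A characterization of its viscosity version by means of exhaustion functions was later given in \cite{MP}.

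The lower curvature bound serves one purpose: through the comparison theorem, it produces functions with Hessian bounded from above. The same need arises in a central question of the potential theory of negatively curved manifolds, which goes back to Greene and Wu \cite{GW}. Let $M$ be a Cartan-Hadamard manifold, that is, complete, simply connected and with $\Sect\le0$. Let $\overline M=M\cup M(\infty)$ be its compactification with the cone topology. The \emph{Dirichlet problem at infinity} is said to be solvable if every continuous function on $M(\infty)$ has a continuous extension to $\overline M$ which is harmonic in $M$.

Suppose that $\Sect\le-1$, and let $r$ be the distance from a point. Anderson \cite{And} and Sullivan \cite{S} proved solvability when the curvature is also bounded from below. Anderson's proof rests on Choi's reduction \cite{C} of the problem to the construction of convex sets. Borb\'ely \cite{B1} allowed the curvature to diverge at a small exponential rate, and Hsu \cite{H} reached the condition
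\begin{equation}\label{hsu}
-Ce^{(2-\varepsilon)r}\le\Sect\le-1 ,\qquad \varepsilon>0 .
\end{equation}
See \cite{J} for an analytic proof, and \cite{CHR} for convexity at infinity under bounds of exponential type. On the other hand, the examples of Ancona \cite{Anc} and Borb\'ely \cite{B2} show that $\Sect\le-1$ alone is not enough. To the best of our knowledge, the order of growth in \eqref{hsu} has not been improved, and the rate at which solvability breaks down was not known.

In this paper we determine that rate, and we give an answer to the problem of \cite{MR}. In both cases the lower curvature bound is replaced by a condition on volumes.

\medskip
Throughout, $m=\dim M\ge2$. We fix $o\in M$ and write $r(x)=d(x,o)$, $B_t=\{r<t\}$ and $V(t)=\mathrm{Vol}(B_t)$. We identify $M(\infty)$ with the unit sphere of $T_oM$. The truncated cones
$$
T(\xi,\varepsilon,t)=\{x\in M:\ r(x)>t,\ \angle_o(\xi,x)<\varepsilon\}
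$$
are the traces on $M$ of a basis of neighbourhoods of $\xi\in M(\infty)$.

\begin{Theorem}\label{convex}
Let $M$ be a Cartan-Hadamard manifold with $\Sect\le-1$, and assume that
\begin{equation}\label{test}
e^{-t}\log\log V(t)\in L^1(+\infty).
\end{equation}
Then, for every $\xi\in M(\infty)$, $\varepsilon\in(0,\pi/2)$ and $t>0$, there exist $t'\ge t$ and a closed convex domain $\mathcal C$ with smooth boundary such that
\begin{equation}\label{inclusions}
T(\xi,\varepsilon/2,t')\subset M\setminus\mathcal C\subset T(\xi,\varepsilon,t).
\end{equation}
\end{Theorem}

\begin{Corollary}\label{dirichlet}
Let $M$ be a Cartan-Hadamard manifold with $\Sect\le-1$. If \eqref{test} holds, the Dirichlet problem at infinity is uniquely solvable. This is the case, in particular, if
\begin{equation}\label{ricci}
\Ric\ge-\exp\big(Ce^{\lambda r}\big)\met\qquad\text{for some } C>0,\ \lambda\in(0,1).
\end{equation}
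\end{Corollary}

\begin{Remark}
Condition \eqref{hsu} forces $\log\log V(t)=O(t)$, while \eqref{test} allows $\log\log V(t)$ to be as large as $e^t/t^2$. Moreover, \eqref{test} is independent of $o$ and puts no pointwise restriction on how negative the curvature is.
\end{Remark}

\begin{Remark}
Theorem \ref{convex} is not tied to the Laplacian. For instance, if $\Gamma\subset M(\infty)$ is closed and $\xi\notin\Gamma$, then for small $\varepsilon$ the set $\mathcal C$ contains all the rays from $o$ to $\Gamma$. Hence the convex hull of these rays accumulates at infinity exactly on $\Gamma$. Property \eqref{inclusions} is also the strict convexity condition used in \cite{RT} and \cite{CHR} to solve the asymptotic Dirichlet problem for the $p$-Laplacian and for the minimal graph equation.
\end{Remark}

The range of $\lambda$ in \eqref{ricci} is optimal.

\begin{Theorem}\label{example}
There exist a smooth $3$-dimensional Cartan-Hadamard manifold and a constant $C>0$ such that
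$$
-\exp\big(Ce^{r}\big)\le\Sect\le-1
$$
and the Dirichlet problem at infinity is not solvable.
\end{Theorem}

We now come back to the maximum principle. Grigor'yan (see \cite{G}) proved that a complete manifold is stochastically complete provided that
\begin{equation}\label{grig}
\frac{t}{\log V(t)}\notin L^1(+\infty).
\end{equation}
By \cite{PRS}, stochastic completeness is equivalent to the weak maximum principle for the Laplacian. In non-positive curvature the same test yields a much stronger conclusion.

\begin{Theorem}\label{omori}
Let $M$ be a Cartan-Hadamard manifold satisfying \eqref{grig}. Then there is a smooth proper function $w:M\to[0,+\infty)$ with
$$
|\nabla w|\le1,\qquad \Hess w\le\met ,
$$
and the Omori-Yau maximum principle for the Hessian holds on $M$.
\end{Theorem}

\begin{Corollary}\label{cones}
Let $M$ be a complete $m$-dimensional manifold with $\Sect\le0$ whose universal covering satisfies \eqref{grig}. Then no isometric immersion $M\to\mathbb R^{2m-1}$ has image in a non-degenerate cone.
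\end{Corollary}

\begin{Remark}
In \cite{MR} this is obtained under the assumption
$$
\Sect\ge-B^2(1+r^2)\prod_{j=1}^N\log^{(j)}r ,
$$
which implies \eqref{grig} on the universal covering by Bishop's theorem. Some growth restriction is necessary, because of Nadirashvili's complete bounded minimal disc \cite{N}.
\end{Remark}

Let us describe the method. In non-positive curvature the functions $-d(\cdot,y)$ are concave. The classical log-sum-exp regularization of the maximum of $N$ of them has Hessian bounded from above by a multiple of $\log N$, and $N$ is controlled by volumes. This replaces the upper Hessian comparison, and it leads quickly to Theorem \ref{omori}.

For Theorem \ref{convex} we follow the scheme of \cite{And} and \cite{B1}, in which a convex set is enlarged in successive steps whose visual angles are summable. The new point is that a step at distance $r$ from $o$ is built from points $y$ lying on a much smaller sphere $\partial B_R$. Seen from distance $r$, these points lie within an angle of order $e^{R-r}$. So it is enough that $r-R$ be of order $\log\log V(R+1)$, and this is the origin of \eqref{test}. The manifold of Theorem \ref{example} is a warped product with a tangential drift, an idea taken from \cite{B2} (see also \cite{ATU}). Our warping function is explicit and is designed to have the critical growth.

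\section{Proof of the Theorems}

We collect the tools that will be used. Let $M$ be a Cartan-Hadamard manifold. Each function $d_y=d(\cdot,y)$ is convex, and every ball has at least the Euclidean volume. If $\Sect\le-1$, then $\Hess r\ge\met-dr^2$, and the hinge and angle comparison theorems with the hyperbolic plane hold. See \cite{P} for these facts.

Let $\omega_m$ be the volume of the Euclidean unit ball, and set
$$
\ell(t)=\max\Big\{1,\ \log\frac{2^mV(t+1)}{\omega_m}\Big\}.
$$
This function is non-decreasing. By a \emph{net} in a compact set we mean a maximal subset whose points have mutual distances at least $1$. Every point of the set is then at distance less than $1$ from the net. Since the balls of radius $1/2$ about the points of a net are disjoint,
\begin{equation}\label{net}
\text{a net contained in }\partial B_t\text{ has at most }e^{\ell(t)}\text{ points.}
\end{equation}

Given smooth functions $\psi_1,\dots,\psi_N$ and $\mu>0$, define
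\begin{equation}\label{soft}
F=\frac1\mu\log\sum_{i=1}^Ne^{\mu\psi_i},\qquad p_i=e^{\mu(\psi_i-F)} .
\end{equation}
Then $p_i>0$, $\sum p_i=1$, and
\begin{equation}\label{soft0}
\max_i\psi_i\le F\le\max_i\psi_i+\frac{\log N}{\mu}.
\end{equation}
Differentiating, we get $dF=\sum p_i\,d\psi_i$ and
$$
\Hess F=\sum p_i\Hess\psi_i+\mu\Big(\sum p_i\,d\psi_i^2-dF^2\Big).
$$
Therefore, at a point where $|\nabla\psi_i|\le\tau$ for all $i$,
\begin{equation}\label{soft2}
|\nabla F|\le\tau,\qquad \Hess F\le\sum p_i\Hess\psi_i+\mu\tau^2\met .
\end{equation}

Finally, we fix a smooth function $\beta:\mathbb R\to[0,1]$ such that
$$
\beta=0\ \text{ on }(-\infty,-5],\qquad \beta=1\ \text{ on }[-1,+\infty),\qquad 0\le\beta'\le\tfrac12,\qquad|\beta''|\le1 .
$$

\subsection{Proof of Theorem \ref{convex}}

Write $\theta(x)=\angle_o(\xi,x)$. The following lemma provides one step of the construction.

\begin{Lemma}\label{step}
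Let $R\ge1$, $\delta=200e^{-R}$ and $0<\bar\theta<\bar\theta+\delta<\pi$. There is a smooth function $\eta:\{r>R\}\to[0,1]$ which vanishes in a neighbourhood of $\{\theta\le\bar\theta\}$, equals $1$ in a neighbourhood of $\{\theta\ge\bar\theta+\delta\}$, and has the following property. At every point where
\begin{equation}\label{far}
r\ge R+2+\tfrac12\log\ell(R),
\end{equation}
the function $G=r-\eta$ satisfies $\langle\nabla G,\nabla r\rangle>0$, and $\Hess G$ is positive definite on $\ker dG$.
\end{Lemma}

\noindent\textbf{Proof.} Let $Y$ be a net in $\partial B_R\cap\{\theta\ge\bar\theta+\delta\}$. On $\{r>R\}$ consider the smooth functions
$$
\psi_y=r-R-d_y,\qquad y\in Y .
$$
Define $F$ by \eqref{soft} with $\mu=\ell(R)$, and set $\eta=\beta(F)$. By \eqref{net} and \eqref{soft0},
$$
\max_y\psi_y\le F\le\max_y\psi_y+1 .
$$

Suppose that $\theta(x)\ge\bar\theta+\delta$. The segment from $o$ to $x$ crosses $\partial B_R$ at distance less than $1$ from some $y\in Y$. Hence $d_y(x)<r(x)-R+1$, and $F(x)>-1$.

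Suppose instead that $\theta(x)\le\bar\theta$. Then $\angle_o(x,y)\ge\delta$ for every $y\in Y$. We use the hinge comparison, together with the inequalities $\sinh t\ge e^t/3$ for $t\ge1$ and $1-\cos\delta\ge\delta^2/5$. This gives
$$
e^{d_y}\ge\cosh d_y\ge\sinh r\,\sinh R\,(1-\cos\delta)\ge\frac{200^2}{45}\,e^{r-R}>e^{6}e^{r-R}
$$
at $x$. Thus $\psi_y(x)<-6$ for every $y$, and $F(x)<-5$. The assertions on the values of $\eta$ follow.

Next, let $\gamma$ be the angle at $x$ of the geodesic triangle with vertices $o,x,y$, so that $|\nabla\psi_y|=|\nabla r-\nabla d_y|\le\gamma$. Let $\bar\gamma\ge\gamma$ be the corresponding angle of the hyperbolic triangle with the same side lengths. It is acute, because the opposite side has length $R<r$. By the law of sines,
$$
\sin\bar\gamma\le\frac{\sinh R}{\sinh r}\le e^{R-r}.
$$
Consequently
$$
|\nabla\psi_y|\le\tau:=2e^{R-r}\qquad\text{for every }y\in Y .
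$$
Since $d_y$ is convex, $\Hess\psi_y\le\Hess r$. From \eqref{soft2} we deduce that $|\nabla F|\le\tau$ and $\Hess F\le\Hess r+\mu\tau^2\met$. Recalling that $\Hess r\ge0$ and $\mu\ge1$, we obtain
$$
|\nabla\eta|\le\frac\tau2,\qquad
\Hess\eta=\beta'\Hess F+\beta''dF^2\le\frac12\Hess r+2\mu\tau^2\met .
$$
In particular,
$$
\Hess G\ge\frac12\big(\met-dr^2\big)-2\mu\tau^2\met .
$$
Under \eqref{far} we have $\tau^2\le\mu\tau^2\le4e^{-4}<1/12$. Hence $\langle\nabla G,\nabla r\rangle\ge1-\tau/2>0$. If $X\in\ker dG$ is a unit vector, then $|dr(X)|=|d\eta(X)|\le\tau/2$, and so
$$
\Hess G(X,X)\ge\frac12-\frac{\tau^2}8-2\mu\tau^2\ge\frac12-3\mu\tau^2>\frac14 .\qquad\blacktriangle
$$

\medskip
We now put the steps together. For integers $R\ge1$, let $n_R$ be the least integer not smaller than $R+2+\frac12\log\ell(R)$. The sequence $n_R$ is strictly increasing. Since $V$ is monotone, \eqref{test} gives $\sum_Re^{-R}n_{R+1}<+\infty$. Choose an integer $R_0\ge\max\{1,t\}$ so large that
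\begin{equation}\label{sum}
200\sum_{R\ge R_0}e^{-R}(n_{R+1}-n_R)<\frac\varepsilon2 ,
\end{equation}
and set $j_0=n_{R_0}$. For each integer $j\ge j_0$, let $R(j)$ be the integer $R$ such that $n_R\le j<n_{R+1}$. Define
$$
\theta_{j_0}=\frac\varepsilon2,\qquad\theta_{j+1}=\theta_j+200e^{-R(j)} .
$$
By \eqref{sum}, $\theta_j$ increases to a limit $\theta_\infty<\varepsilon$. Let $\eta_j$ and $G_j=r-\eta_j$ be given by Lemma \ref{step} with $R=R(j)$ and $\bar\theta=\theta_j$. Note that \eqref{far} holds for this $R$ on the whole set $\{r\ge j\}$.

Let $v\in T_oM$ be a unit vector, and write $\theta(v)$ for its angle with $\xi$. If $\theta(v)\le\theta_{j_0}$, we set $h(v)=j_0$. If $\theta_j\le\theta(v)\le\theta_{j+1}$, the function $s\mapsto G_j(\exp_osv)$ has positive derivative on $[j,j+1]$. It is at most $j$ for $s=j$, and at least $j$ for $s=j+1$. We define $h(v)\in[j,j+1]$ to be the unique solution of
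$$
G_j\big(\exp_o(h(v)v)\big)=j .
$$
By the properties of $\eta_j$, we have $h=j$ near $\{\theta=\theta_j\}$ and $h=j+1$ near $\{\theta=\theta_{j+1}\}$. So the definitions match, and by the implicit function theorem $h$ is smooth on the cap $\{\theta<\theta_\infty\}$. Moreover, $h\to+\infty$ as $\theta\to\theta_\infty$. It follows that
$$
\mathcal C=M\setminus\big\{\exp_o(sv):\ \theta(v)<\theta_\infty,\ s>h(v)\big\}
$$
is a closed domain with smooth boundary. It satisfies \eqref{inclusions} with $t'=j_0$, and its interior is star-shaped with respect to $o$, hence connected.

It remains to check convexity. Near each of its boundary points, $\mathcal C$ has the form $\{G\le c\}$, where $G$ is either $r$ or one of the $G_j$. In both cases $\Hess G$ is positive definite on $\ker dG$ at that point. Therefore a geodesic segment contained in $\mathcal C$, with endpoints in $\mathrm{Int}\,\mathcal C$, cannot touch $\partial\mathcal C$: at a contact point $G$ would have a local maximum along the segment, with positive second derivative.

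Consider the set of pairs of points of $\mathrm{Int}\,\mathcal C$ whose joining segment lies in $\mathrm{Int}\,\mathcal C$. It is non-empty and open, since segments depend continuously on their endpoints. By what we have just seen, it is also closed in $\mathrm{Int}\,\mathcal C\times\mathrm{Int}\,\mathcal C$. By connectedness it contains all pairs. Thus $\mathrm{Int}\,\mathcal C$ is convex, and so is its closure $\mathcal C$. $\blacktriangle$

\subsection{Proof of Corollary \ref{dirichlet}}

If \eqref{ricci} holds, Bishop's theorem gives $\log\log V(t)=O(e^{\lambda t})$, and \eqref{test} follows. Uniqueness is a consequence of the maximum principle. For existence we use Choi's barrier argument \cite{C}, which we include for completeness.

Extend the datum to a function $\varphi\in C^0(\overline M)$, and let $L=\max|\varphi|$. Let $u_k$ be the harmonic function on $B_k$ which equals $\varphi$ on $\partial B_k$. Since $|u_k|\le L$, a subsequence converges locally uniformly to a harmonic function $u$.

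Fix $\xi\in M(\infty)$ and $\kappa>0$. Choose $\varepsilon,t$ so that $|\varphi-\varphi(\xi)|\le\kappa$ on $T(\xi,\varepsilon,t)$, and let $\mathcal C$ be given by Theorem \ref{convex}. The function $s=d(\cdot,\mathcal C)$ is smooth on $W=M\setminus\mathcal C$. Since $\mathcal C$ is convex and $\Sect\le-1$, the Riccati comparison gives $\Delta s\ge(m-1)\tanh s$ on $W$. Hence $b=1/\cosh s$ satisfies
$$
\Delta b=b\,(\tanh^2s-b^2)-b\tanh s\;\Delta s\le-b^3<0\qquad\text{on }W .
$$
The inequality
$$
|u_k-\varphi(\xi)|\le\kappa+2Lb
$$
holds on $\overline{B_k}\cap\mathcal C$, where $b=1$, and on $\partial B_k\cap W$, by the choice of $\varepsilon$ and $t$. By the maximum principle it holds on $B_k\cap W$ as well. So it is also satisfied by $u$.

If $\angle_o(\xi,x)\le\varepsilon/4$, then \eqref{inclusions} and the Euclidean hinge comparison give
$$
s(x)\ge\min\{r(x)-t',\ r(x)\sin(\varepsilon/4)\}.
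$$
Thus $b(x)\to0$ as $x\to\xi$, and $\limsup_{x\to\xi}|u(x)-\varphi(\xi)|\le\kappa$. Since $\kappa$ is arbitrary, $u$ attains the datum at $\xi$. $\blacktriangle$

\subsection{Proof of Theorem \ref{example}}

Let $\mathbb H^2=\{(x,y):y>0\}$ be the hyperbolic plane, with metric $g=y^{-2}(dx^2+dy^2)$, and let $\rho$ be the distance from $(0,1)$. We take
$$
M=\mathbb H^2\times\mathbb R,\qquad\met=g+f(x,y)^2dz^2,\qquad o=(0,1,0),
$$
for a suitable smooth function $f>0$. This manifold is complete and simply connected, the slices $\{z=\mathrm{const}\}$ are totally geodesic, and $r\ge\rho$. Its curvature operator is diagonalized by the coordinate planes of an orthonormal frame. The corresponding sectional curvatures are $-1$ and the two eigenvalues of $-f^{-1}\Hess_gf$, see \cite{BO}. So the curvature bounds will follow from
\begin{equation}\label{goal}
f\,g\le\Hess_gf\le\exp(Ce^\rho)f\,g .
\end{equation}

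\medskip
\noindent\emph{The warping function.} For $0<h\le1/10$ set
$$
y_h=e^{-11/h},\qquad\Lambda=y_h^{-2}=e^{22/h},\qquad q(y)=\frac{2\Lambda h}{1-y^2/h^2}\quad(0<y<h),
$$
and define
$$
w_h(x,y)=\begin{cases}e^{\Lambda x-q(y)}&\text{if }y<h,\\ 0&\text{if }y\ge h.\end{cases}
$$
This function is smooth, and it extends smoothly to $y=0$. We put
\begin{equation}\label{f}
f=\frac wy,\qquad w=\frac{1+x^2+y^2}2+\sum_{k\ge1}w_{h_k},
\end{equation}
where the sequence $h_k$ is chosen inductively as follows. Let $\widehat w_k$ be the sum of the terms of $w$ which precede $w_{h_k}$. Let $A_k$ be the maximum of $\widehat w_k+|D\widehat w_k|$ on $[1,3]\times[0,1]$, where $D$ is the Euclidean gradient. We take $h_k\le1/(10k)$ so small that, with $\Lambda_k=e^{22/h_k}$,
\begin{equation}\label{choice}
A_k(1+5\Lambda_k)e^{-\Lambda_k/2}\le1,\qquad\text{and}\qquad h_k\le y_{h_{k-1}}\ \text{ if }k\ge2 .
\end{equation}
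The sum in \eqref{f} is locally finite. Its first term contributes $\cosh\rho$ to $f$, and $\Hess_g\cosh\rho=(\cosh\rho)\,g$. In particular,
\begin{equation}\label{basic}
\frac1y\le2\cosh\rho\le2f,\qquad|x|\le\cosh\rho\le e^\rho .
\end{equation}

\medskip
\noindent\emph{The curvature bounds.} For any smooth function $v$ on $\mathbb H^2$, the matrix of $\Hess_g(v/y)-(v/y)g$ in the coordinates $x,y$ is
$$
\frac1y\begin{pmatrix}v_{xx}-v_y/y&v_{xy}\\ v_{xy}&v_{yy}-v_y/y\end{pmatrix}.
$$
We apply this to $v=w_h$ on $\{y<h\}$. Write $f_h=w_h/y$ and $\sigma=y^2/h^2$, and let a prime denote the derivative with respect to $y^2/2$. The matrix becomes $f_hS$, where
$$
S=\begin{pmatrix}\Lambda^2+q'&-\Lambda yq'\\-\Lambda yq'&y^2(q'^2-q'')\end{pmatrix},\qquad
q'=\frac{4\Lambda}{h(1-\sigma)^2},\qquad q''=\frac{16\Lambda}{h^3(1-\sigma)^3}.
$$
We have
$$
\frac{q'^2}{q''}=\frac{\Lambda h}{1-\sigma}\ge2,\qquad\frac{q'^3}{q''}=\frac{4\Lambda^2}{(1-\sigma)^3}\ge2\Lambda^2 .
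$$
Hence $\det S=y^2\big(q'^3-q''(\Lambda^2+q')\big)\ge0$, and $S$ is positive semi-definite. Summing over $k$, we obtain the first inequality in \eqref{goal}.

For the second one, observe that $q\ge1$ and $q'=q^2/(\Lambda h^3)\le q^2$. Since $y<1$,
$$
\Hess_gf_h-f_hg\le y^2f_h\,(\operatorname{tr}S)\,g\le f_h(\Lambda^2+2q^4)\,g .
$$
Let $h=h_k$, so that $f_h\le f$. Where $q\le2\Lambda|x|$ we have $f_hq^4\le16\Lambda^4x^4f$. Elsewhere, $f_hq^4\le y^{-1}q^4e^{-q/2}\le Cf$ by \eqref{basic}. In both cases
$$
\Hess_gf_{h_k}-f_{h_k}g\le C\Lambda_k^4(1+x^4)f\,g ,
$$
with an absolute constant $C$. At a given point only the indices with $h_k>y$ contribute. By \eqref{basic} they satisfy $k\le1/h_k\le2e^\rho$, and thus $\Lambda_k\le\exp(44e^\rho)$. Summing over these indices and using $|x|\le e^\rho$, we get the second inequality in \eqref{goal}.

\medskip
\noindent\emph{A superharmonic function.} Fix $k$, write $h=h_k$ and $\Lambda=\Lambda_k$, and consider the box
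$$
\Omega_k=\{1<x<3,\quad y_h<y<h/2,\quad|z|<h\}.
$$
By \eqref{choice}, the terms of index greater than $k$ vanish on $\Omega_k$, so that $w=\widehat w_k+w_h$ there. Since $\sigma\le1/4$, on $\Omega_k$ we have
$$
w_h\ge e^{\Lambda/2},\qquad D\log w_h=(\Lambda,-yq'),\qquad\frac{4\Lambda}h\le q'\le\frac{64\Lambda}{9h}.
$$
In particular $|D\log w_h|\le5\Lambda$. Using \eqref{choice} again,
$$
|D\log w-D\log w_h|=\frac{|D\widehat w_k-\widehat w_k\,D\log w_h|}{w}\le1 .
$$
Set $P=w_x/w$ and $Q=-w_y/(yw)$. As $1/y\le\sqrt\Lambda$, we deduce that
\begin{equation}\label{PQ}
P\ge\Lambda-1,\qquad0\le Q\le\frac{8\Lambda}h\qquad\text{on }\Omega_k .
\end{equation}
The Laplacian of $M$ is $\Delta=y^2\mathcal L$, where
$$
\mathcal L=\partial_x^2+\partial_y^2-\frac1y\,\partial_y+P\,\partial_x-Qy\,\partial_y+\frac1{w^2}\,\partial_z^2 .
$$
Consider the functions
$$
\chi_1=e^{(1-x)/h},\qquad\chi_2=\frac{2y}h,\qquad\chi_3=\frac{y_h}y\,e^{10(3-x)/h},\qquad\chi_4=\frac{z^2}{h^2}.
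$$
From \eqref{PQ}, $y^{-2}\le\Lambda=e^{22/h}$ and $h\le1/10$, we obtain on $\Omega_k$
\begin{align*}
\mathcal L\chi_1&=\Big(\frac1{h^2}-\frac Ph\Big)\chi_1\le-\chi_1\le-e^{-2/h},\\
\mathcal L\chi_2&=-\frac2h\Big(\frac1y+Qy\Big)\le0,\\
\mathcal L\chi_3&=\Big(\frac{100}{h^2}-\frac{10P}h+\frac3{y^2}+Q\Big)\chi_3\le\Big(\frac{100}{h^2}+\frac{10}h+3\Lambda-\frac{2\Lambda}h\Big)\chi_3\le0,\\
\mathcal L\chi_4&=\frac2{h^2w^2}\le\frac{2e^{-\Lambda}}{h^2}\le e^{-2/h}.
\end{align*}
Therefore $\chi=\chi_1+\chi_2+\chi_3+\chi_4$ is positive and superharmonic on $\Omega_k$. It is at least $1$ on every face of $\Omega_k$, with the possible exception of the face $E_k$ where $x=3$. At the point $a_k=(2,h^2,0)\in\Omega_k$,
\begin{equation}\label{small}
\chi(a_k)=e^{-1/h}+2h+h^{-2}e^{-1/h},
\end{equation}
which tends to $0$ as $k\to+\infty$.

\medskip
\noindent\emph{Conclusion.} For $c=2,3$, let $\xi_c\in M(\infty)$ be the limit of the geodesic $y\mapsto(c,y,0)$ as $y\to0$. These two points are distinct, because the slice $\{z=0\}$ is a totally geodesic hyperbolic plane. Clearly $a_k\to\xi_2$. The translations in $z$ are isometries, and they act continuously on $\overline M$. Hence the faces $E_k$ converge uniformly to $\xi_3$.

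Let $u\in C^0(\overline M)$ be harmonic in $M$. Then $\kappa_k=\max_{E_k}|u-u(\xi_3)|$ tends to $0$. The inequality
$$
|u-u(\xi_3)|\le\kappa_k+2\big(\max|u|\big)\chi
$$
holds on $\partial\Omega_k$, hence on $\Omega_k$. Evaluating it at $a_k$ and using \eqref{small}, we find $u(\xi_2)=u(\xi_3)$. So a datum which separates $\xi_2$ from $\xi_3$ has no harmonic extension. $\blacktriangle$

\subsection{Proof of Theorem \ref{omori}}

Let $R\ge16$, and let $Y$ be a net in $\partial B_{2R}$. The functions
$$
\psi_y=-\sqrt{1+d_y^2},\qquad y\in Y,
$$
are smooth and concave on $M$, and $|\nabla\psi_y|\le1$. Define $F$ by \eqref{soft} with $\mu=2\ell(2R)/R$. By \eqref{net}, \eqref{soft0} and \eqref{soft2},
$$
F<-\frac R2\ \text{ on }\overline{B_R},\qquad F\ge-\sqrt2>-\frac R6\ \text{ on }\partial B_{2R},
$$
$$
|\nabla F|\le1,\qquad\Hess F\le\frac{2\ell(2R)}R\met .
$$
Hence $\beta(1+12F/R)$ vanishes near $\overline{B_R}$ and equals $1$ near $\partial B_{2R}$. Let $\eta_R$ be equal to this function on $B_{2R}$, and to $1$ outside. Then $\eta_R$ is smooth, $d\eta_R$ is supported in $B_{2R}\setminus\overline{B_R}$, and
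$$
|\nabla\eta_R|\le\frac6R,\qquad\Hess\eta_R\le\frac{12\,\ell(2R)+144}{R^2}\met\le\frac{156\,\ell(2R)}{R^2}\met .
$$
We now set
$$
w=\frac1{156}\sum_{k\ge4}c_k\,\eta_{2^k},\qquad c_k=\min\Big\{1,\ \frac{4^k}{\ell(2^{k+1})}\Big\}.
$$
The sum is locally finite and the differentials of its terms have disjoint supports. Thus $|\nabla w|\le1$ and $\Hess w\le\met$. For large $k$, the monotonicity of $V$ gives
$$
\int_{2^{k+1}+1}^{2^{k+2}+1}\frac{t\,dt}{\log V(t)}\le C\,\frac{4^k}{\ell(2^{k+1})}.
$$
So \eqref{grig} implies $\sum c_k=+\infty$, and $w$ is proper.

Finally, let $u\in C^2(M)$ be bounded from above, and let $\varepsilon>0$. The function $u-\varepsilon w$ attains its maximum at some point $x_\varepsilon$, where $|\nabla u|\le\varepsilon$ and $\Hess u\le\varepsilon\met$. Moreover, $u(x_\varepsilon)\ge u(x)-\varepsilon w(x)$ for every $x\in M$. Hence $u(x_\varepsilon)\to u^*$ as $\varepsilon\to0$. $\blacktriangle$

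\subsection{Proof of Corollary \ref{cones}}

The case $\chi=0$ of the second main theorem of \cite{MR} reads as follows. If an $m$-manifold with $\Sect\le0$ satisfies the weak maximum principle for the Hessian, and $m<n<2m$, then it admits no isometric immersion into a non-degenerate cone of $\mathbb R^n$. By Theorem \ref{omori}, this applies to the universal covering of $M$ with $n=2m-1$. An immersion of $M$ would lift to an immersion of the covering with the same image. $\blacktriangle$

\section{Ending remarks}

We first comment on the two assumptions of Theorem \ref{omori}. The growth condition is sharp. Consider a model metric $dr^2+\sigma(r)^2g_{\mathbb S^{m-1}}$ with $\sigma$ convex and $\log\sigma(t)=t^2\log^{1+\varepsilon}t$ for large $t$. This is a Cartan-Hadamard manifold which just fails \eqref{grig}. Since $V/V'\in L^1(+\infty)$, it is stochastically incomplete, see \cite{G}. So even the weak maximum principle for the Laplacian fails on it.

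Furthermore, in contrast with Grigor'yan's theorem, the result does not extend to arbitrary complete manifolds. Let $N$ be one of the models above, and let $f>0$ be a smooth integrable function on $N$. The warped product $N\times_f\mathbb S^1$ is complete and has finite volume. Its slices are totally geodesic copies of $N$. Hence a function that violates the weak maximum principle for the Hessian on $N$ still violates it when lifted to the product.

We conclude with two observations on Theorem \ref{example}. The proof of Corollary \ref{dirichlet} uses \eqref{test} only through the sets $\mathcal C$. So the conclusion of Theorem \ref{convex} also fails in the example, where $\log\log V(t)=O(e^t)$ by Bishop's theorem. This shows that the weight $e^{-t}$ in \eqref{test} cannot be replaced by $e^{-(1+\varepsilon)t}$ for any $\varepsilon>0$. We have not proved the finer statement that every growth rate violating \eqref{test} is compatible with a counterexample.

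\end{document}
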